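\documentclass[reqno,letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmdef}[theorem]{Theorem / Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\M{\mathbb M}
\def\U{\mathbb U}
\def\GL{\mathbb{GL}}
\def\A{\mathscr A}
\def\B{\mathscr B}
\def\F{\mathscr F}
\def\NN{\mathcal N}
\def\sT{\mathsf T}
\def\sS{\mathsf S}
\def\ex{\varepsilon}
\def\p{\varphi}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\bK{\overline K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\asy}[1]{[\![#1]\!]}

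\begin{document}

\title{The Large-$N$ Limit of the Matrix $\Phi^4_3$ Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the renormalized Langevin dynamics of the $N\times N$ matrix $\Phi^4$ field on $\R^3$ converges, as a noncommutative stochastic process, to the solution of a free stochastic partial differential equation. The result holds for every positive coupling, every mass and all times, and the ultraviolet cutoff may be removed at any rate as $N\to\infty$. Operator norms converge as well as traces. The driving noise ranges over a two-parameter family that includes the Hermitian and complex matrix models. This carries the convergence theorems of Biane and Kemp from matrix Brownian motions to a quantum field theory that needs renormalization beyond Wick ordering. The proof rests on operator norm estimates, uniform in $N$ and in the cutoff, obtained by sewing in time.
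\end{abstract}

\tableofcontents

\section{Introduction}

Write $\M_N$ for the algebra of complex $N\times N$ matrices, $\|\cdot\|$ for its operator norm, and $\tr=\frac1N\Tr$. Scalars are identified with multiples of the identity. A \emph{GUE white noise} is a centered Gaussian family of Hermitian matrices $X^N(f)$, linear in the real function $f\in L^2(\R_+\times\R^3)$, with
\[ \E\,[X^N(f)]_{ij}[X^N(f')]_{kl}=\tfrac1N\langle f,f'\rangle\,\delta_{il}\delta_{jk}. \]
Its large-$N$ limit is a \emph{free white noise}: a semicircular family $x(f)$ with covariance $\langle f,f'\rangle$ in a $W^*$-probability space $(\A,\tau)$, where $\tau$ is a faithful normal trace.

\begin{definition}
Fix $r,s\ge0$, not both zero, and set $\mu=s+r$, $\nu=s-r$. Given independent GUE white noises $X^N,Y^N$ and freely independent free white noises $x,y$, let
\[ W^N=i\sqrt r\,X^N+\sqrt s\,Y^N,\qquad w=i\sqrt r\,x+\sqrt s\,y. \]
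\end{definition}

These are the space-time versions of the noises that drive Kemp's Brownian motions on $\GL_N$ and their free limits \cite{Kemp}. We study the equation which reads, formally,
\begin{equation}\label{e.formal}
\partial_t\Phi=(\Delta-1)\Phi-\lambda(\Phi\Phi^*\Phi+m\Phi)+W^N,\qquad \Phi\colon\R_+\times\R^3\to\M_N,
\end{equation}
where $\lambda>0$ and $m\in\R$. Its solution is a distribution in space, so the cubic term has to be renormalized.

Let $P_t=e^{t(\Delta-1)}$, with kernel $K_t$. For $0<\ex\le1$ put
\[ Q_\ex(t,x)=\int_0^\infty K_{t+2\rho+2\ex}(x)\,d\rho,\qquad c_\ex=Q_\ex(0,0),\qquad \beta_\ex=\int_0^\infty\!\!\int_{\R^3}K_t(x)Q_\ex(t,x)^2\,dx\,dt. \]
As $\ex\to0$, the two constants diverge like $\ex^{-1/2}$ and $\log(1/\ex)$. They multiply the real-linear maps
\begin{align}
\sT A&=2\mu A+\nu\tr A^*,\notag\\
\sS A&=3\mu^2A+2\nu^2\tr A+4\mu\nu\tr A^*+N^{-2}\big((3\mu^2+2\nu^2)A+4\mu\nu A^*\big).\label{e.S}
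\end{align}
Set $F(A)=AA^*A$ and $F_c(A)=F(A)-c\,\sT A+mA$. The solution of the linear equation, started from $0$ at time $a$ and driven by the smoothed noise $P_\ex W^N$, is
\[ Z_a(t,x)=Z_a^{N,\ex}(t,x)=W^N\big((u,y)\mapsto\mathbf 1_{a<u<t}\,K_{t-u+\ex}(x-y)\big). \]

\begin{definition}\label{d.dyn}
Let $\Phi_0^N\colon\R^3\to\M_N$ be deterministic, bounded in norm by $L$ and $L$-Lipschitz, with $L$ independent of $N$. The {\bf matrix $\Phi^4_3$ dynamics} with cutoff $\ex$ is the solution $\Phi=\Phi^{N,\ex}$ of
\begin{equation}\label{e.SPDE}
\Phi(t)=P_t\Phi_0^N+Z_0(t)-\int_0^tP_{t-u}\big[\lambda F_{c_\ex}(\Phi(u))+\lambda^2\beta_\ex\,\sS\Phi(u)\big]\,du.
\end{equation}
We write $V^{N,\ex}=\Phi^{N,\ex}-Z_0^{N,\ex}$. For real $g\in L^1\cap L^2(\R^3)$ we write $\Phi(t,g)=\int\Phi(t,x)g(x)\,dx$.
\end{definition}

\begin{remark}
For $(r,s)=(0,2)$ and Hermitian initial data, $\Phi$ stays Hermitian, and (\ref{e.formal}) is the Parisi--Wu dynamics \cite{PW} of the Hermitian matrix field with formal density
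\[ \exp\Big(-N\int_{\R^3}\Tr\big(\tfrac12|\nabla\Phi|^2+\tfrac12(1+\lambda m)\Phi^2+\tfrac\lambda4\Phi^4\big)\,dx\Big). \]
Thus $\lambda$ is the 't~Hooft coupling \cite{tHooft}. The case $r=s$ is the complex matrix model.
\end{remark}

We assume that $(\Phi_0^N(x))_{x\in\R^3}$ converges in noncommutative distribution to a family $(\p_0(x))_{x\in\R^3}$ in $\A$, taken free from $w$. We call this convergence \emph{strong} if the norms of all $*$-polynomials converge too. For example, $\Phi_0^N=0$ converges strongly.

\begin{thmdef}\label{t.free}
In (\ref{e.SPDE}), replace $W^N$, $\Phi^N_0$, $\tr$, $N^{-2}$ by $w$, $\p_0$, $\tau$, $0$. The resulting equation has a unique norm-continuous solution $\p^\ex=z_0^\ex+v^\ex$ that is bounded on each $[0,T]\times\R^3$. As $\ex\to0$, $v^\ex$ converges in operator norm, uniformly on these sets, to a function $v$ that is bounded on $\R_+\times\R^3$. The {\bf free $\Phi^4_3$ dynamics} is
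\[ \p(t,g)=w\big((u,y)\mapsto\mathbf 1_{u<t}\,P_{t-u}g(y)\big)+\int v(t,x)g(x)\,dx\in\A. \]
\end{thmdef}

Our main result is the following. It is proved, along with Theorem \ref{t.free}, in Section \ref{s.conv}.

\begin{theorem}\label{t.main}
Let $\lambda>0$ and $m\in\R$, and let $\ex_N\to0$ be any sequence of cutoffs. Then $\Phi^{N,\ex_N}$ converges to $\p$ as a noncommutative stochastic process. Precisely, for all $t_1,\dots,t_n\ge0$, all real $g_1,\dots,g_n\in L^1\cap L^2(\R^3)$ and every noncommutative $*$-polynomial $f$,
\[ \tr f\big(\Phi^{N,\ex_N}(t_1,g_1),\dots,\Phi^{N,\ex_N}(t_n,g_n)\big)\longrightarrow\tau\big[f\big(\p(t_1,g_1),\dots,\p(t_n,g_n)\big)\big] \]
in $L^p$ for every $p<\infty$. If the initial data converge strongly, then also
\[ \big\|f\big(\Phi^{N,\ex_N}(t_1,g_1),\dots,\Phi^{N,\ex_N}(t_n,g_n)\big)\big\|\longrightarrow\big\|f\big(\p(t_1,g_1),\dots,\p(t_n,g_n)\big)\big\|\quad\text{in probability.} \]
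\end{theorem}

The interaction survives in the limit: Proposition \ref{p.nontrivial} exhibits a nonzero fourth free cumulant of $\p$.

Theorem \ref{t.main} belongs to a line of work that begins with Biane \cite{Biane}, who showed that Brownian motion on $\U_N$ converges to the solution of a free stochastic differential equation. Kemp \cite{Kemp} proved the corresponding theorem on $\GL_N$, which Biane had conjectured. It has since been extended to operator norms \cite{BCC} and to eigenvalues \cite{BCKP}. Nonlinear free diffusions in finitely many variables are studied in \cite{BS2,GS}.

A long-standing aim of this subject is to describe the large-$N$ limit of a matrix quantum field theory by an operator-valued \emph{master field} \cite{GG}. For Yang--Mills theory in the plane, Biane's process accomplishes this \cite{Levy}. For theories that are not exactly solvable, Greensite and Halpern \cite{GH} and Douglas \cite{Douglas} proposed to take the limit in the Langevin equation; in Douglas's formulation the noise becomes a free white noise. Theorem \ref{t.main} justifies this passage, at all finite times, for the quartic interaction in three dimensions. We do not address the limit $t\to\infty$.

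For $N=1$, the local theory of (\ref{e.formal}) is due to Hairer \cite{Hairer}, and global bounds were proved in \cite{MW,GuHo,MoW}. The large-$N$ limit of the dynamics of the $O(N)$ \emph{vector} model, which is of mean-field type, is treated in \cite{SSZZ}; see also the survey \cite{Shen}. The closest work to ours is that of Chandra, Hairer and Peev \cite{CHP}. They construct local-in-time solutions of the $\Phi^4_3$ equation on the torus driven by $q$-Gaussian noise, which for $q=0$ is the self-adjoint free equation. Their theorem concerns the limiting equation alone. We know of no published convergence theorem for the matrix dynamics in three dimensions.

The main obstacle is a product such as $ZVZ$, in which the unknown stands between two singular factors. To control it, \cite{CHP} replaces the operator norm by a stronger Banach algebra norm on $q$-Gaussian operators. We need estimates that hold for matrices, with constants independent of their size. For a random matrix $A$ and a random field $\psi$, let
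\[ \|A\|_p=(\E\|A\|^p)^{1/p},\qquad \|\psi\|_p=\sup_{x\in\R^3}\|\psi(x)\|_p. \]

\begin{theorem}\label{t.est}
There is a constant $C=C(r,s,\lambda,m,L)$ such that, for all $2\le p\le N$, $t\ge0$ and $0<\ex'\le\ex\le1$,
\begin{align}
\|V^{N,\ex}(t)\|_p&\le C,\label{e.apriori}\\
\|V^{N,\ex}(t)-V^{N,\ex'}(t)\|_p&\le Ce^{Ct}\big(\ex^{1/100}+e^{-N/p}\big).\label{e.cauchy}
\end{align}
\end{theorem}

Theorem \ref{t.est} is proved in Section \ref{s.prop}. The starting point is that a renormalized product $ZAZ$ is well behaved in operator norm when $A$ is \emph{independent} of $Z$. We therefore expand the solution to second order in $\lambda$ over a short interval $[a,t]$. In this expansion, everything inserted between factors of the new noise is known at time $a$. We then control the error by repeated bisection of the interval. Neither regularity structures nor paracontrolled calculus are used.

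The bisection argument follows Davie's approach to rough differential equations \cite{Davie}; see \cite{Gub} for its use in a partial differential equation. The use of adaptedness is in the spirit of L\^e's stochastic sewing lemma \cite{Le}. Choosing the scale according to the size of the solution is an idea from \cite{MoW}.

\section{Background}

Until Section \ref{s.conv}, $N$ is fixed and suppressed from the notation. We write $\lesssim$ for an inequality up to a constant depending only on $r,s,\lambda,m,L$. Constants that may depend on the cutoff are written $C_\ex$. Moment exponents are at least $2$, and $0<\ex'\le\ex\le1$. We set
\[ \theta=\tfrac1{100},\qquad\alpha=\tfrac14+\theta,\qquad\kappa_p=(1+p/N)^{1/2}. \]
The $\sigma$-field generated by the noise up to time $a$ is $\F_a$.

\subsection{Heat Kernel Bounds}

Let $\bK_\rho\ge K_\rho$ be the kernel of $e^{\rho\Delta}$. For $b\ge0$ and fixed $0\le\gamma<\frac32$,
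\begin{equation}\label{e.avg}
\bK_\rho(x)\lesssim(\rho+|x|^2)^{-3/2},\qquad\int\bK_\rho(x-y)(b+|y|^2)^{-\gamma}\,dy\lesssim(\rho+b)^{-\gamma}.
\end{equation}
For $\rho\le1$ and $u\ge0$, the mean value theorem gives
\begin{align}
\|K_\rho(\cdot-y)-K_{\rho+u}\|_{L^1}&\lesssim\min\{1,(u+|y|^2)/\rho\}^{1/2},\label{e.shift}\\
|K_{\rho+\ex}-K_{\rho+\ex'}|&\lesssim(\ex/\rho)^\theta\,(\bK_{\rho+\ex}+\bK_{\rho+\ex'}+\bK_{4\rho}).\label{e.Kdiff}
\end{align}
Since $Q_{\ex'}(t,x)-Q_\ex(t,x)=\int_{\ex'}^\ex K_{t+2\rho}(x)\,d\rho$, we also have
\begin{equation}\label{e.Q}
0\le Q_\ex(t,x)\lesssim t^{-1/2},\qquad|Q_\ex(t,x)-Q_{\ex'}(t,x)|\lesssim(\ex/t)^\theta\,t^{-1/2}.
\end{equation}

\subsection{Matrix Wick Products}

Let $G=W(f)$, $G'=W(f')$, and let $A$ be deterministic. Then
\begin{equation}\label{e.contr}
\E[GAG']=\nu\langle f,f'\rangle\tr A,\qquad\E[\tr(AG)G']=\nu\langle f,f'\rangle N^{-2}A.
\end{equation}
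The same formulas hold if both $G$ and $G'$ are replaced by their adjoints. If just one is, $\nu$ becomes $\mu$.

\begin{lemma}\label{l.counter}
Let $G_1,G_2$ be independent copies of $W(f)$, where $\|f\|_{L^2}=1$. Then
\[ \tfrac12\,\E\,D^2F(A)[G_1,G_1]=\sT A,\qquad\tfrac12\,\E\,D^3F\big[G_1,G_2,D^2F(A)[G_1,G_2]\big]=\sS A. \]
\end{lemma}

\begin{proof}
The first expression is $\E(G_1G_1^*A+G_1A^*G_1+AG_1^*G_1)=\sT A$. For the second, let
\[ B=D^2F(A)[G_1,G_2]=G_1G_2^*A+G_2G_1^*A+G_1A^*G_2+G_2A^*G_1+AG_1^*G_2+AG_2^*G_1. \]
By the symmetry between $G_1$ and $G_2$, we must compute $\E(G_1G_2^*B+BG_1^*G_2+G_1B^*G_2)$. Applying (\ref{e.contr}) twice to each word gives
\begin{align*}
\E\,G_1G_2^*B=\E\,BG_1^*G_2&=\mu^2A+\nu^2\tr A+\mu\nu\tr A^*+N^{-2}\big((\mu^2+\nu^2)A+\mu\nu A^*\big),\\
\E\,G_1B^*G_2&=\mu^2A+2\mu\nu\tr A^*+N^{-2}\big(\mu^2A+2\mu\nu A^*\big).
\end{align*}
The three terms add up to (\ref{e.S}).
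\end{proof}

A \emph{trace monomial} is a word in some letters and their adjoints, multiplied by normalized traces of other such words. If some letters are Gaussian matrices, $\wick{\mathfrak m}$ denotes the result of Wick ordering the products of their entries.

The next lemma reduces operator norm estimates to scalar integrals. It is a finite-$N$ version, with matrix coefficients, of the Haagerup inequality for Wigner integrals \cite{BS1}. The method of bounding each pairing separately is that of \cite{Buchholz}. We use the standard bound $\|H\|_p\lesssim\kappa_p$ for a GUE matrix $H$ with $\E\tr H^2=1$.

\begin{lemma}\label{l.wick}
Let $\mathfrak m(A_1,\dots,A_l;G_1,\dots,G_k)$ be a trace monomial in which each letter occurs once. Let
\[ \Psi=\int a(\omega)\,\wick{\mathfrak m\big(A_1(\omega),\dots,A_l(\omega);W(f_{\omega,1}),\dots,W(f_{\omega,k})\big)}\,d\omega, \]
where $\omega$ is a parameter, $a$ is deterministic and scalar, and the random matrices $A_i(\cdot)$ are independent of the family $W(f_{\cdot,j})$. Put $b(\omega)=|a(\omega)|\,\big\|\prod_i\|A_i(\omega)\|\big\|_{L^p}$. Then, with $C_k$ depending only on $k$ and $\mu$,
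\[ \|\Psi\|_p^2\le C_k\,\kappa_p^{2k}\iint b(\omega)b(\omega')\prod_{j=1}^k\big\langle|f_{\omega,j}|,|f_{\omega',j}|\big\rangle\,d\omega\,d\omega'. \]
\end{lemma}

\begin{proof}
Condition on the $A_i$. Let $n=\lceil p/2\rceil+N$ and
\[ g=\int|a(\omega)|\prod_i\|A_i(\omega)\|\;|f_{\omega,1}|\otimes\dots\otimes|f_{\omega,k}|\,d\omega. \]
Wick's formula writes $\E\Tr(\Psi\Psi^*)^n$ as a sum over those pairings $\pi$ of the $2nk$ Gaussian letters in which no pair lies within one factor. The integrand for $\pi$ consists of the scalars $a$, the covariances, a power $N^{e(\pi)}$, and a product of normalized traces of words in the $A_i$ and $A_i^*$. This last product is bounded by the product of the norms of its letters.

The term $\pi$ is therefore at most $\mu^{nk}N^{e(\pi)}$ times the contraction of $2n$ copies of $g$ along $\pi$. No copy is contracted with itself, so the Cauchy--Schwarz inequality bounds the contraction by $\|g\|_{L^2}^{2n}$.

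The sum of $N^{e(\pi)}$ over all pairings is $\E\Tr(\mathfrak m\mathfrak m^*)^n$ evaluated at $A_i=I$ and $G_j=H$. This is at most $N\|H\|_{2nk}^{2nk}$. Since $N^{1/2n}\le2$ and $\kappa_{2nk}\le C_k\kappa_p$, the conditional $L^p$ norm of $\|\Psi\|$ is at most $C_k\kappa_p^k\|g\|_{L^2}$. Finally, apply Minkowski's inequality in $L^{p/2}$ to the double integral $\|g\|_{L^2}^2$.
\end{proof}

\subsection{The Equation with a Cutoff}

Let $B=-\lambda F_{c_\ex}-\lambda^2\beta_\ex\sS$, so that $(\partial_t-\Delta+1)V=B(V+Z_0)$. The following standard fact serves only to show that certain quantities are finite.

\begin{lemma}\label{l.exist}
Equation (\ref{e.SPDE}) has a unique continuous solution with polynomial growth in $x$, locally uniformly in $t$. It is adapted, and $\sup_{t\ge0}\|\Phi(t)\|_p\le C_\ex p^{3/2}$.
\end{lemma}

\begin{proof}
First multiply $Z_0$ by a smooth compactly supported function $0\le\chi(x)\le1$. The equation for $V$ then has a bounded local solution. If $e,e'$ are unit vectors with $Ve=\|V\|e'$ and $V^*e'=\|V\|e$, then $\langle e',F(V)e\rangle=\|V\|^3$. Young's inequality gives $\Re\langle e',B(V+Z)e\rangle\le C_\ex(1+\|Z\|^3)$ for every matrix $Z$. The maximum principle, applied to the functions $\Re\langle e',Ve\rangle$, yields
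\[ \|V(t,x)\|\le L+C_\ex\int_0^tP_{t-u}\big(1+\|Z_0(u,\cdot)\|^3\big)(x)\,du. \]
Hence the solution is global and obeys the stated bounds, uniformly in $\chi$.

The map $F$ is the gradient of the convex function $\frac14\Tr(AA^*)^2$, so $B$ is one-sided Lipschitz for the Hilbert--Schmidt norm. The energy estimate in $L^2(e^{-|x|}dx)$ now gives both convergence as $\chi\uparrow1$ and uniqueness.
\end{proof}

\section{Estimates for a Single Time Step}\label{s.step}

Let $0\le a<t$ with $h=t-a\le1$. Let $\psi$ be an $\F_a$-measurable field with all $\|\psi\|_p$ finite, and put
\[ U(u)=P_{u-a}\psi+Z_a(u),\qquad(\mathcal If)(u)=\int_a^uP_{u-\sigma}f(\sigma)\,d\sigma. \]
Solve the equation from the value $\psi$ at time $a$ as a formal power series in $\lambda$. The first three coefficients at time $t$ are
\[ S^0_{a,t}(\psi)=U(t),\qquad S^1_{a,t}(\psi)=-\mathcal IF_{c_\ex}(U)(t),\qquad S^2_{a,t}(\psi)=\mathcal I\big(DF_{c_\ex}(U)[\mathcal IF_{c_\ex}(U)]-\beta_\ex\sS U\big)(t). \]
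We measure the data in the norm
\[ |\psi|_{h,p}=h^{-\theta}\sup_{0<\rho\le h}\rho^{\alpha}\|P_\rho\psi\|_p. \]
It does not increase under $P_u$, and $|\psi|_{h/2,p}\le2|\psi|_{h,p}$. Moreover, for all $0\le u\le u'$,
\begin{equation}\label{e.norms}
|\psi|_{h,p}\le h^{1/4}\|\psi\|_p,\qquad|Z_u(u')|_{h,p}\lesssim\kappa_p,\qquad|Z^\ex_u(u')-Z^{\ex'}_u(u')|_{h,p}\lesssim(\ex/h)^\theta\kappa_p.
\end{equation}
Indeed, $\|P_\rho Z_u(u')\|_p\lesssim\kappa_p\rho^{-1/4}$ by (\ref{e.Q}). For the last bound, write $Z^\ex-Z^{\ex'}=(P_{\ex-\ex'}-1)Z^{\ex'}$ and apply (\ref{e.shift}) to $P_{\rho/2}$.

\begin{proposition}\label{p.step}
Let $e_1=\frac14$ and $e_2=\frac23$. For $n=1,2$ there is a decomposition $S^n_{a,t}(\psi)=\sum_{l=0}^{2n+1}S^{n,l}_{a,t}(\psi,\dots,\psi)$ into random real $l$-linear maps with the following property. If $\psi_1,\dots,\psi_l$ are $\F_a$-measurable and $\sum_i1/p_i\le1/p$, then
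\begin{equation}\label{e.step}
\|S^{n,l}_{a,t}(\psi_1,\dots,\psi_l)\|_p\lesssim h^{e_n}\,\kappa_p^{2n+1-l}\prod_{i=1}^l|\psi_i|_{h,p_i}.
\end{equation}
The difference of the maps for the cutoffs $\ex$ and $\ex'$ satisfies (\ref{e.step}) with an additional factor $(\ex/h)^\theta$.
\end{proposition}

The proof occupies the rest of this section. We take $a=0$ and evaluate at a point $\bx_0=(h,x_0)$.

\subsection{The Wick Expansion}

Write $\bx=(u,x)$ and $\by=(\sigma,y)$, where $0<\sigma<u<h$, and let $\rho=u-\sigma$. Primed variables are used in the same way. We have $Z_0(\bx)=W(f_\bx)$, where
\[ q(\bx,\by):=\langle f_\bx,f_\by\rangle=Q_\ex(u-\sigma,x-y)-Q_\ex(u+\sigma,x-y). \]
In particular $c_\ex-q(\bx,\bx)=Q_\ex(2u,0)$; call this number $c(u)$. Lemma \ref{l.counter} gives $F_{c_\ex}(U(\bx))=\wick{F_{c(u)}(U(\bx))}$, where only $Z_0$ is Wick ordered. The same holds for the derivative. The product formula for Wick polynomials now yields
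\begin{equation}\label{e.product}
DF_{c_\ex}(U(\bx))\big[F_{c_\ex}(U(\by))\big]=\sum_{j=0}^1q(\bx,\by)^j\,\wick{B_j(U(\bx),U(\by))}\;+\;q(\bx,\by)^2\,\sS U(\by),
\end{equation}
where the last term comes from Lemma \ref{l.counter}, and
\[ B_0(A,A')=DF_{c(u)}(A)[F_{c(\sigma)}(A')],\qquad B_1(A,A')=\E\,D^2F(A)\big[G_1,DF_{c(\sigma)}(A')[G_1]\big]. \]

Assign weight $1$ to each matrix letter, and weight $2$ to each of the scalars $c(u)$, $c(\sigma)$, $m$. Every monomial of $F_{c(u)}$ has weight $3$. By (\ref{e.contr}), $B_j$ is a sum of boundedly many trace monomials with bounded coefficients, each of weight $2-j$ at $\bx$ and $3-j$ at $\by$.

Substitute $U(\bx)=P_u\psi(x)+Z_0(\bx)$ and expand. We define $S^{n,l}$ by collecting the terms with $l$ occurrences of $\psi$, and labeling these occurrences $\psi_1,\dots,\psi_l$ in a fixed order.

\subsection{The Convergent Terms}

Here we treat $S^1$, and the terms $j=0,1$ of (\ref{e.product}) in $S^2$. Let $\langle u\rangle=h^\theta u^{-\alpha}$, which is at least $u^{-1/4}$ for $u\le h$. Then
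\[ \|P_u\psi_i\|_{p_i}\le\langle u\rangle|\psi_i|_{h,p_i},\qquad c(u)+|m|\lesssim\langle u\rangle^2,\qquad0\le q(\bx,\by)\lesssim\langle\rho\rangle^2. \]
With $d=|u-u'|+|x-x'|^2$, the first bound in (\ref{e.avg}) gives
\[ \langle|f_\bx|,|f_{\bx'}|\rangle\lesssim\int_0^h(h/\rho)^{2\theta}(\rho+d)^{-3/2}\,d\rho\lesssim h^{2\theta}d^{-2\alpha}. \]
By (\ref{e.Kdiff}) and (\ref{e.Q}), these bounds remain true when $c$, $q$ or $f$ is replaced by $(h/\ex)^\theta$ times its difference for the two cutoffs. Each term is multilinear in these objects. After telescoping, the estimate for differences therefore has the same proof as (\ref{e.step}).

Now apply Lemma \ref{l.wick} and H\"older's inequality. Each unit of weight at $\bx$ contributes to the double integral at most a constant times
\[ \Gamma(\bx,\bx')=\langle u\rangle\langle u'\rangle+h^{2\theta}\big(|u-u'|+|x-x'|^2\big)^{-2\alpha}, \]
and similarly at $\by$. Apart from the factors $\kappa_p$ and $|\psi_i|_{h,p_i}$, the squared norms are thus bounded by
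\begin{equation}\label{e.ints}
\iint\bK(\bx_0-\bx)\bK(\bx_0-\bx')\,\Gamma(\bx,\bx')^3\quad\text{and}\quad\iint\bK(\bx_0-\bx)\bK(\bx_0-\bx')\,\Gamma(\bx,\bx')^{2-j}J_j(\bx,\bx'),
\end{equation}
for $S^1$ and $S^2$ respectively. Here $\bK(\rho,x)=\bK_\rho(x)$ and
\[ J_j(\bx,\bx')=\iint\bK(\bx-\by)\bK(\bx'-\by')\,\big(\langle\rho\rangle\langle\rho'\rangle\big)^{2j}\,\Gamma(\by,\by')^{3-j}\,d\by\,d\by'. \]
By parabolic scaling, the integrals (\ref{e.ints}) equal $h^{1/2}$ and $h^{3/2}$ times their values at $h=1$. It remains to show that those values are finite, so let $h=1$.

For $k=2,3$ we have
\[ \Gamma(\by,\by')^k\lesssim(\sigma\sigma')^{-k\alpha}+|\sigma-\sigma'|^{1-2k\alpha}|y-y'|^{-2}. \]
By (\ref{e.avg}), integrating $|y-y'|^{-2}$ against the two heat kernels gives at most $C(\rho\rho')^{-1/2}$. Since $3\alpha<1$,
\begin{equation}\label{e.gamma}
\iint\bK(\bx-\by)\bK(\bx'-\by')\Gamma(\by,\by')^k\lesssim1+\int_0^u\!\!\int_0^{u'}\frac{d\sigma'\,d\sigma}{(u-\sigma)^{1/2}(u'-\sigma')^{1/2}|\sigma-\sigma'|^{6\alpha-1}}\lesssim1,
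\end{equation}
uniformly in $\bx,\bx'$. The last step is Young's convolution inequality: $6\alpha-1=0.56$, so all three factors are locally in $L^{3/2}$. This bounds the first integral in (\ref{e.ints}). Used with $k=3$ and then $k=2$, it also bounds the second one for $j=0$.

For $j=1$, use $\Gamma(\by,\by')^2\lesssim(\sigma\sigma')^{-2\alpha}+(|\sigma-\sigma'|+|y-y'|^2)^{-4\alpha}$. By (\ref{e.avg}), the spatial integral of the second term is at most a constant times
\[ (\rho+\rho'+|\sigma-\sigma'|)^{-4\alpha}\le|u-u'|^{-1/4}(\rho\rho')^{1/8-2\alpha}. \]
Since $4\alpha-\frac18<1$, we get $J_1\lesssim(uu')^{-4\theta}+|u-u'|^{-1/4}$. Also $\Gamma(\bx,\bx')\le(uu')^{-\alpha}+|u-u'|^{-2\alpha}$. The product of these two bounds is integrable over $(u,u')\in[0,1]^2$, as required.

\subsection{The Logarithmically Divergent Term}

It remains to combine the last term of (\ref{e.product}) with the counterterm $-\beta_\ex\sS U$. For $0<\rho<u$ let
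\[ \Sigma_{u,\rho}(y)=K_\rho(y)\big(Q_\ex(\rho,y)-Q_\ex(2u-\rho,y)\big)^2,\qquad\beta(u)=\beta_\ex-\int_0^u\!\!\int\Sigma_{u,\rho}(y)\,dy\,d\rho. \]
By (\ref{e.Q}),
\[ 0\le\Sigma_{u,\rho}\lesssim\rho^{-1}\bK_\rho,\qquad0\le\beta(u)\lesssim\int_u^\infty e^{-\rho}\,\frac{d\rho}\rho+u^{-1/2}\int_0^u\rho^{-1/2}\,d\rho\lesssim1+\log\frac1u. \]
The contribution to $S^2$ is the image, under the bounded map $\sS$, of
\begin{equation}\label{e.sunset}
\int_0^h\!\!\int_0^u\!\!\int\Sigma_{u,\rho}(y)\,P_{h-u}\big[U(u-\rho,\cdot-y)-U(u)\big]\,dy\,d\rho\,du-\int_0^h\beta(u)P_{h-u}U(u)\,du.
\end{equation}
This is linear in $U$, so we treat the two parts of $U$ separately. Let $\Lambda=|\psi|_{h,p}$ for the part $P_u\psi$, and $\Lambda=\kappa_p$ for the part $Z_0$. Put $\ell=h-u$. In both cases $\|P_{\ell/2}U(\sigma)\|_p\lesssim\langle\ell\rangle\Lambda$ for all $\sigma$.

We have $U(u)=P_\rho U(u-\rho)+Z_{u-\rho}(u)$, with the last term present only for the part $Z_0$. It satisfies
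\[ \|P_\ell Z_{u-\rho}(u)\|_p\lesssim\kappa_p\Big(\int_0^\rho(\ell+\rho')^{-3/2}\,d\rho'\Big)^{1/2}\lesssim\kappa_p\,\rho^{1/4}\ell^{-1/2}. \]
Write $P_\ell=P_{\ell/2}P_{\ell/2}$ and apply (\ref{e.shift}) to one factor. This gives
\[ \big\|P_\ell\big[U(u-\rho,\cdot-y)-U(u)\big]\big\|_p\lesssim\Big(\frac{\rho+|y|^2}{\ell}\Big)^{1/4}\langle\ell\rangle\Lambda. \]
The $y$-integral in (\ref{e.sunset}) is therefore $O(\rho^{-3/4}\ell^{-1/4}\langle\ell\rangle\Lambda)$. Hence (\ref{e.sunset}) has norm at most a constant times $h^{3/4}(1+\log\frac1h)\Lambda\lesssim h^{2/3}\Lambda$.

For the difference of two cutoffs, telescope again. By (\ref{e.Q}) and (\ref{e.shift}), the differences of $\Sigma_{u,\rho}$, of $\beta(u)$ and of the noise terms obey the same bounds with additional factors $(\ex/\rho)^\theta$, $(\ex/u)^\theta$ and $(\ex/\ell)^\theta$. All the integrals still converge, and they gain a factor $(\ex/h)^\theta$. This completes the proof of Proposition \ref{p.step}. \qed

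\section{Properties of the Matrix Dynamics}\label{s.prop}

We now prove Theorem \ref{t.est}. Put
\[ \NN_{a,t}=\lambda S^1_{a,t}+\lambda^2S^2_{a,t},\qquad S_{a,t}=S^0_{a,t}+\NN_{a,t},\qquad R_{a,t}=\Phi(t)-S_{a,t}(\Phi(a)). \]
Since $Z_0(t)=P_{t-a}Z_0(a)+Z_a(t)$, we have
\begin{equation}\label{e.V}
V(t)=P_{t-a}V(a)+\NN_{a,t}(\Phi(a))+R_{a,t}.
\end{equation}

\subsection{Bisection}

Let $h=t-a\le1$ and $b=(a+t)/2$. From the definitions,
\begin{equation}\label{e.bisect}
R_{a,t}=R_{b,t}+P_{t-b}R_{a,b}+\mathcal E_{a,t}+\mathcal D_{a,t},
\end{equation}
where
\begin{align*}
\mathcal E_{a,t}&=\NN_{b,t}(\Phi(b))-\NN_{b,t}\big(S_{a,b}(\Phi(a))\big),\\
\mathcal D_{a,t}&=S_{b,t}\big(S_{a,b}(\Phi(a))\big)-S_{a,t}(\Phi(a)).
\end{align*}

\begin{lemma}\label{l.bisect}
Suppose that $\kappa_p\lesssim M$ and $|\Phi(a)|_{h,50p}+|\Phi(b)|_{h,50p}\lesssim M$, where $1\le M\le h^{-1/10}$. Then
\[ \|\mathcal E_{a,t}\|_p\lesssim h^{1/2}M^4\,\|R_{a,b}\|_{2p},\qquad\|\mathcal D_{a,t}\|_p\lesssim h^{7/6}M^{25}. \]
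\end{lemma}

\begin{proof}
The fields $\psi_n=S^n_{a,b}(\Phi(a))$ are $\F_b$-measurable. By (\ref{e.norms}) and Proposition \ref{p.step},
\[ |\psi_0|_{h,10p}\lesssim M,\qquad|\psi_1|_{h,10p}\lesssim h^{1/2}M^3,\qquad|\psi_2|_{h,10p}\lesssim h^{11/12}M^5. \]
In particular $|S_{a,b}(\Phi(a))|_{h,10p}\lesssim M$.

By telescoping, $\mathcal E_{a,t}$ is a sum of terms $\lambda^nS^{n,l}_{b,t}(\cdots)$. In each, one argument is $R_{a,b}$, and the others are $\Phi(b)$ or $S_{a,b}(\Phi(a))$. All these arguments are $\F_b$-measurable, and $|R_{a,b}|_{h,2p}\le h^{1/4}\|R_{a,b}\|_{2p}$. Proposition \ref{p.step} gives the first bound.

The formal power series solution is unique, so it is unchanged by restarting at time $b$. Hence, for each fixed $\psi$, the polynomials $S_{b,t}(S_{a,b}(\psi))$ and $S_{a,t}(\psi)$ in $\lambda$ agree modulo $\lambda^3$. As $S^0_{b,t}$ is affine, $\mathcal D_{a,t}$ is the sum of the terms
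\begin{equation}\label{e.defect}
\lambda^{n+n_1+\dots+n_l}S^{n,l}_{b,t}(\psi_{n_1},\dots,\psi_{n_l}),\qquad n\in\{1,2\},\quad n+n_1+\dots+n_l\ge3.
\end{equation}
For $n=1$, the power of $h$ in the bound for such a term is at least $\frac14+\frac{11}{12}=\frac76$. For $n=2$ it is at least $\frac23+\frac12=\frac76$. The power of $M$ is at most $25$.
\end{proof}

\subsection{The Remainder}

The bound on $\mathcal E_{a,t}$ involves a higher moment of $R_{a,b}$. To close the estimates we control all moments at once. Let $M_*\ge1$ be a large constant, to be chosen depending only on $r,s,\lambda,m,L$. For $M_0\ge M_*$ define
\[ M_p=M_0(1+p/N),\qquad h_p=M_p^{-1000},\qquad Y_p=M_p^{251}. \]
Then $h_p^{1/4}Y_p=M_p$, $\kappa_p\le M_p^{1/2}$, and $M_{kp}\le kM_p$ for $k\ge1$. We fix $M_0$ to be the \emph{least} number $\ge M_*$ such that
\begin{equation}\label{e.boot}
\sup_{t\ge0}\|V(t)\|_p\le Y_p\qquad\text{for all }p\ge2.
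\end{equation}
It exists by Lemma \ref{l.exist}, although for now it may depend on $N$ and $\ex$. No implicit constant in this subsection or the next depends on $M_0$ or $M_*$. By (\ref{e.norms}) and (\ref{e.boot}), for any fixed $k$,
\begin{equation}\label{e.PhiM}
|\Phi(a)|_{h,kp}\lesssim M_p\qquad(a\ge0,\ h\le h_p).
\end{equation}

\begin{proposition}\label{p.rem}
If $M_*$ is large enough, then $\|R_{a,t}\|_p\lesssim(t-a)^{9/8}$ whenever $p\ge2$ and $0<t-a\le h_p$.
\end{proposition}

\begin{proof}
Let
\[ \varrho(q,p)=\sup_{0<t-a\le h_p}(t-a)^{-9/8}\|R_{a,t}\|_q. \]
We first check that this is finite. With $\psi=\Phi(a)$ in the notation of Section \ref{s.step},
\[ R_{a,t}=-\mathcal I\Big(\lambda\big(F_{c_\ex}(\Phi)-F_{c_\ex}(U)\big)+\lambda^2\beta_\ex\sS(\Phi-U)+\lambda^2DF_{c_\ex}(U)[\mathcal IF_{c_\ex}(U)]\Big)(t), \]
and $\Phi-U=\mathcal IB(\Phi)$. Every term contains two time integrals. By Lemma \ref{l.exist}, $\varrho(q,p)$ is therefore bounded by $C_\ex$ times a fixed power of $q$.

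Fix $p$ and let $q\in\{p,2p,4p,8p\}$. By (\ref{e.bisect}), (\ref{e.PhiM}) and Lemma \ref{l.bisect},
\[ \varrho(q,p)\le2^{-1/8}\varrho(q,p)+Ch_p^{1/2}M_p^4\,\varrho(2q,p)+Ch_p^{1/24}M_p^{25}. \]
Absorbing the first term gives $\varrho(q,p)\lesssim1+h_p^{2/5}\varrho(2q,p)$. Four applications yield
\[ \varrho(p,p)\lesssim1+h_p^{8/5}\varrho(16p,p). \]
For $h_{16p}\le t-a\le h_p$ we use the crude bound $\|R_{a,t}\|_{16p}\lesssim Y_p$, which follows from (\ref{e.V}), (\ref{e.boot}) and Proposition \ref{p.step}. Since $h_{16p}\gtrsim h_p$ and $Y_ph_p^{-9/8}\le h_p^{-3/2}$, it gives $\varrho(16p,p)\le\varrho(16p,16p)+Ch_p^{-3/2}$. Therefore
\[ \varrho(p,p)\le C+Ch_p^{8/5}\varrho(16p,16p)\qquad\text{for all }p\ge2. \]

Take $M_*$ so large that $Ch_p^{8/5}\le\frac12$ for all $p$, and iterate this inequality $k$ times. Since $h_{16^jp}\to0$, the product of the factors $Ch_{16^jp}^{8/5}$ over $j<k$ decays faster than any geometric sequence. On the other hand, $\varrho(16^kp,16^kp)$ grows at most geometrically. Letting $k\to\infty$ gives $\varrho(p,p)\le2C$.
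\end{proof}

\subsection{A Bound Uniform in Time}

The sign of the nonlinearity enters through the following inequality.

\begin{lemma}\label{l.damp}
Let $\gamma_h(y)=y(1+2\lambda hy^2)^{-1/2}$. For any random field $\psi$,
\[ \Big\|P_h\psi-\lambda\int_0^hP_{h-u}F(P_u\psi)\,du\Big\|_p\le\gamma_h(\|\psi\|_p)+\tfrac32\lambda^2h^2\|\psi\|_{5p}^5. \]
\end{lemma}

\begin{proof}
With $A_u=P_u\psi$, the field on the left is
\[ \frac1h\int_0^hP_{h-u}\big(A_u-\lambda hF(A_u)\big)\,du. \]
The singular values of $A-\lambda hF(A)$ are $|y-\lambda hy^3|$, where $y$ runs over those of $A$. Taylor's theorem gives $|y-\lambda hy^3|\le\gamma_h(y)+\frac32\lambda^2h^2y^5$, and the right side is increasing in $y$. Thus
\[ \|A-\lambda hF(A)\|\le\gamma_h(\|A\|)+\tfrac32\lambda^2h^2\|A\|^5. \]
The function $y\mapsto\gamma_h(y^{1/p})^p$ is concave, since its derivative is $(1+2\lambda hy^{2/p})^{-1-p/2}$. The lemma follows from Jensen's inequality and the fact that $P_u$ contracts each norm $\|\cdot\|_q$.
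\end{proof}

\begin{proof}[Proof of (\ref{e.apriori})]
Fix $p\ge2$ and write $h,M,Y$ for $h_p,M_p,Y_p$. In (\ref{e.V}) take $t=a+h$, and substitute $\Phi(a)=Z_0(a)+V(a)$. The part of $S^1_{a,t}$ that is cubic in $V(a)$ is $-\int_0^hP_{h-u}F(P_uV(a))\,du$. We apply Lemma \ref{l.damp} to this part, together with $P_hV(a)$.

By Proposition \ref{p.step}, the rest of $S^1_{a,t}$ is $O(h^{1/4}\kappa_pM^2)$, and $S^2_{a,t}$ is $O(h^{2/3}M^5)$. The remainder is $O(h^{9/8})$ by Proposition \ref{p.rem}. The error in Lemma \ref{l.damp} is $O(h^2Y^5)=O(h^{3/4}M^5)$. Each of these is $O(h^{1/4}M^{5/2})$, so
\[ \|V(a+h)\|_p\le\gamma_h(\|V(a)\|_p)+Ch^{1/4}M^{5/2}. \]
For $M_*$ large, $\lambda hY^2$ is small. Hence, for an absolute constant $c>0$,
\[ \gamma_h(Y/2)\le Y/2-c\lambda hY^3=Y/2-c\lambda h^{1/4}M^3. \]
If also $c\lambda M_*^{1/2}\ge C$, then $\|V(a)\|_p\le Y/2$ implies $\|V(a+h)\|_p\le Y/2$.

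For $t\le h$, (\ref{e.V}) with $a=0$ gives $\|V(t)\|_p\le L+C\le Y/2$, again for $M_*$ large. By induction, (\ref{e.boot}) holds with $Y_p/2$ in place of $Y_p$, for every $p$. Minimality of $M_0$ forces $M_0=M_*$. Therefore
\begin{equation}\label{e.allp}
\sup_{t\ge0}\|V(t)\|_p\le\big(M_*(1+p/N)\big)^{251}\qquad(p\ge2),
\end{equation}
which contains (\ref{e.apriori}).
\end{proof}

\subsection{Removing the Cutoff}

\begin{proof}[Proof of (\ref{e.cauchy})]
Write $\delta$ for the difference of a quantity at the cutoffs $\ex$ and $\ex'$. Now that $M_0=M_*$, the number $h_0=h_{250N}$ is a constant. For $h\le h_0$ and all exponents $q\le250N$, both solutions satisfy
\[ \kappa_q\lesssim1,\qquad\|V(a)\|_q\lesssim1,\qquad|\Phi(a)|_{h,q}\lesssim1,\qquad\|R_{a,a+h}\|_q\lesssim h^{9/8}. \]

Fix $2\le p\le N$, and define $p_*$ by $1/p_*=1/p-1/(2N)$. By interpolation,
\begin{equation}\label{e.interp}
\|\psi\|_{p_*}\le\|\psi\|_p^{1-p/N}\|\psi\|_{2p}^{p/N}\le e\big(\|\psi\|_p+e^{-N/p}\|\psi\|_{2p}\big).
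\end{equation}
Let
\[ \eta(t)=\sup_{u\le t}\|\delta V(u)\|_p+\ex^\theta+e^{-N/p}. \]
By (\ref{e.norms}) and (\ref{e.interp}), $|\delta\Phi(u)|_{h,p_*}\lesssim h^{-\theta}\eta(t)$ for $u\le t$.

In Proposition \ref{p.step} and the proof of Lemma \ref{l.bisect}, each of $\NN_{a,t}(\Phi(a))$, $\mathcal D_{a,t}$ and $\mathcal E_{a,t}$ was written as a sum of compositions of multilinear maps, with at most $25$ arguments in all. Telescope each difference. In each resulting term, one map or one argument is replaced by its difference. A difference of maps, or of the noise $Z_a(b)$, contributes $(\ex/h)^\theta$. A difference of arguments is measured with exponent $p_*$, and the other arguments with exponent $50N$. This is allowed because $1/p_*+24/(50N)\le1/p$.

With $h=t-a\le h_0$, the same count of powers of $h$ as before gives
\begin{gather*}
\|\delta[\NN_{a,t}(\Phi(a))]\|_p\lesssim h^{1/4-\theta}\eta(t),\qquad\|\delta\mathcal D_{a,t}\|_p\lesssim h^{7/6-\theta}\eta(t)\le h^{9/8}\eta(t),\\
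\|\delta\mathcal E_{a,t}\|_p\lesssim h^{1/2}\|\delta R_{a,b}\|_{p_*}+h^{1/2+9/8-\theta}\eta(t)\lesssim h^{1/2}\|\delta R_{a,b}\|_p+h^{9/8}\eta(t).
\end{gather*}
The last step uses (\ref{e.interp}).

For $h_1\le h_0$, let $\zeta(T)$ be the supremum of $(t-a)^{-9/8}\|\delta R_{a,t}\|_p$ over $t\le T$ and $0<t-a\le h_1$. It is finite, and (\ref{e.bisect}) gives
\[ \zeta(T)\le(2^{-1/8}+Ch_1^{1/2})\,\zeta(T)+C\eta(T). \]
Choosing $h_1$ to be a small constant, we obtain $\zeta(T)\lesssim\eta(T)$. By (\ref{e.V}), $\eta(a+h)\le\eta(a)+Ch^{1/4-\theta}\eta(a+h)$ for $h\le h_1$. Thus $\eta$ at most doubles over intervals of a fixed small length. Since $\eta(0)=\ex^\theta+e^{-N/p}$, this proves (\ref{e.cauchy}).
\end{proof}

\section{Convergence of the Dynamics}\label{s.conv}

We first let $N\to\infty$ with the cutoff fixed. Theorem \ref{t.est} then allows us to remove the cutoff.

\subsection{Convergence for a Fixed Cutoff}

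For a sequence $A=(A^N)$ of random matrices, let
\[ \asy A=\sup_{p\ge2}\limsup_{N\to\infty}\|A^N\|_p. \]
By H\"older's inequality, this seminorm is submultiplicative. Consider pairs $(A,a)$ with $a\in\A$ and $\asy A<\infty$, under the seminorm $\max\{\asy A,\|a\|\}$. Let $\B$ be the closed unital $*$-algebra generated by the pairs $(W^N(f),w(f))$ and $(\Phi_0^N(x),\p_0(x))$.

\begin{lemma}\label{l.B}
Let $(A,a)\in\B$. Then $\tr A^N\to\tau(a)$ in every $L^p$, the pair $(\tr A^N,\tau(a))$ belongs to $\B$, and $\|a\|\le\liminf_N\|A^N\|_2$. If the initial data converge strongly, then $\|A^N\|\to\|a\|$ in probability.
\end{lemma}

\begin{proof}
Take finitely many independent GUE matrices, together with uniformly bounded deterministic matrices that converge in noncommutative distribution. Voiculescu's theorem \cite{V91,V98} says that the normalized trace of any $*$-polynomial in them converges in probability to its free value. If the deterministic matrices converge strongly, then so does the norm of the polynomial. This is Male's extension \cite{Male} of the Haagerup--Thorbj{\o}rnsen theorem \cite{HT}.

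Moments are bounded, so the traces converge in every $L^p$. Both convergence statements pass to the closure. The pair $(\tr A^N,\tau(a))$ is at distance zero from a constant, so it lies in $\B$. Finally, $\|A^N\|\ge(\tr|A^N|^{2k})^{1/2k}$, which tends in probability to $\tau(|a|^{2k})^{1/2k}$. Let $k\to\infty$ and use the faithfulness of $\tau$.
\end{proof}

\begin{proposition}\label{p.fixed}
For fixed $\ex$, the free equation in Theorem \ref{t.free} has a unique global solution. The pairs $(V^{N,\ex}(t,x),v^\ex(t,x))$ belong to $\B$, as do their integrals against any $g\in L^1(\R^3)$.
\end{proposition}

\begin{proof}
For families indexed by a time interval times $\R^3$, define the seminorm by inserting a supremum over $(t,x)$ inside the $\limsup$. Call a family of pairs \emph{regular} if it takes values in $\B$ and is bounded and uniformly continuous. Uniform continuity means that the seminorm of the family of increments over distances at most $d$ tends to $0$ with $d$.

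Regularity is preserved by sums, products, adjoints, traces and limits. It is also preserved by integration against the space-time heat kernel over a time interval. Indeed, Riemann sums show that the values lie in $\B$, and continuity follows from the continuity of translations in $L^1$. The pairs formed from $Z_a$ and from $P_t\Phi_0^N$ are regular, the latter by the Lipschitz assumption. Terms carrying a factor $N^{-2}$ have seminorm zero.

Suppose that $\p^\ex$ exists on $[0,a]$ and that $(\Phi^{N,\ex},\p^\ex)$ is regular there. This holds for $a=0$. For $t\ge a$ the equation is
\[ \Phi=U+\mathcal IB(\Phi),\qquad U(t)=P_{t-a}\Phi(a)+Z_a(t), \]
and $U$ forms a regular family with its free counterpart. By (\ref{e.allp}), both $\Phi$ and $U$ have seminorm at most some $C_\ex$, independent of $a$. By Lemma \ref{l.B}, the free counterpart of $U$ obeys the same bound.

The map $B$ is bounded and Lipschitz on the ball of radius $2C_\ex$, for either seminorm. The Picard iteration started from $U$ is therefore a contraction in that ball on $[a,a+d]$, with $d>0$ independent of $a$. Its iterates are regular. On the matrix side they converge to the fixed point $\Phi$. On the free side they converge to a solution, which is unique by Gronwall's inequality. The solution thus extends, as a regular family, to $[0,a+d]$, and by induction to every $[0,T]$. Integrals against $g$ are limits of Riemann sums.
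\end{proof}

\subsection{Convergence of the Renormalized Process}

\begin{proof}[Proof of Theorems \ref{t.free} and \ref{t.main}]
By Proposition \ref{p.fixed}, Lemma \ref{l.B} and Theorem \ref{t.est},
\[ \|v^\ex(t,x)\|\le C,\qquad\|v^\ex(t,x)-v^{\ex'}(t,x)\|\le Ce^{Ct}\ex^\theta\qquad(\ex'\le\ex). \]
This proves Theorem \ref{t.free}.

Now let $\ex_N\to0$ and fix $\ex>0$. For large $N$ we may apply (\ref{e.cauchy}) with $\ex'=\ex_N$. It shows that the pair $(V^{N,\ex_N}(t,g),v(t,g))$ is within $Ce^{Ct}\ex^\theta\|g\|_{L^1}$ of the pair $(V^{N,\ex}(t,g),v^\ex(t,g))\in\B$. Since $\ex$ is arbitrary and $\B$ is closed, it belongs to $\B$.

The linear part is $Z_0^{N,\ex_N}(t,g)=W^N(f_N)$, where $f_N(u,\cdot)=\mathbf 1_{u<t}P_{t-u+\ex_N}g$ converges in $L^2$ to $\mathbf 1_{u<t}P_{t-u}g$. Hence
\[ \big(\Phi^{N,\ex_N}(t,g),\p(t,g)\big)\in\B. \]
Every $*$-polynomial in such pairs is in $\B$ too. Lemma \ref{l.B} gives both conclusions of Theorem \ref{t.main}.
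\end{proof}

We finish by showing that the real and imaginary parts of $\p$ do not form a semicircular family.

\begin{proposition}\label{p.nontrivial}
Let $\Phi^N_0=0$ and $a_t=\p(t,K_t)$. There is $c>0$ such that, for all small $t>0$,
\[ \tau\big((a_ta_t^*)^2\big)-2\tau(a_ta_t^*)^2\le-c\,t^{-1/2}. \]
\end{proposition}

Odd moments vanish by the symmetry $w\mapsto-w$, so the left side is the fourth free cumulant of $(a_t,a_t^*,a_t,a_t^*)$.

\begin{proof}
By Propositions \ref{p.step} and \ref{p.rem}, uniformly in $N$ and $\ex$ and in the norm $\|\cdot\|_4$,
\[ \Phi(t,K_t)=A_0+\lambda A_1+\lambda A_3+O(t^{2/3}). \]
Here $A_0=Z_0(t,K_t)=O(t^{-1/4})$, the term $A_1$ is linear in the noise, and
\[ A_3=-\int_0^t\!\!\int K_{2t-u}(x)\,\wick{F(Z_0(u,x))}\,dx\,du. \]
Both $A_1$ and $A_3$ are $O(t^{1/4})$, since the monomials in Section \ref{s.step} were bounded separately.

Expand $\E\tr(AA^*)^2-2(\E\tr AA^*)^2$ for $A=\Phi(t,K_t)$. The terms involving only the Gaussian matrix $A_0+\lambda A_1$ cancel as $N\to\infty$, and $A_3$ is orthogonal to this matrix. What remains is
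\[ 4\lambda\,\Re\,\E\tr(A_3A_0^*A_0A_0^*)+O(t^{-1/12}). \]
Exactly one non-crossing pairing contributes to this expectation. Letting $N\to\infty$ and then $\ex\to0$, we find that the cumulant equals
\[ -4\lambda\mu^3\int_0^t\!\!\int K_{2t-u}(x)\Big(\int_0^uK_{2t-u+2\rho}(x)\,d\rho\Big)^3dx\,du+O(t^{-1/12}). \]
By parabolic scaling, the integral is asymptotic to a positive multiple of $t^{-1/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCC} M.~Banna, M.~Capitaine and G.~C\'ebron. Strong convergence of multiplicative Brownian motions on the general linear group. arXiv:2507.13922.

\bibitem{Biane} P.~Biane. Free Brownian motion, free stochastic calculus and random matrices. In \emph{Free Probability Theory}, Fields Inst. Commun. 12, 1997, 1--19.

\bibitem{BS1} P.~Biane and R.~Speicher. Stochastic calculus with respect to free Brownian motion and analysis on Wigner space. \emph{Probab. Theory Related Fields} 112 (1998).

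\bibitem{BS2} P.~Biane and R.~Speicher. Free diffusions, free entropy and free Fisher information. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 37 (2001).

\bibitem{BCKP} T.~Brailovskaya, N.~A.~Cook, T.~Kemp and F.~Parraud. Eigenvalues of Brownian motions on $\mathrm{GL}(N,\mathbb C)$. arXiv:2511.10535.

\bibitem{Buchholz} A.~Buchholz. Operator Khintchine inequality in non-commutative probability. \emph{Math. Ann.} 319 (2001).

\bibitem{CHP} A.~Chandra, M.~Hairer and M.~Peev. Noncommutative regularity structures. arXiv:2509.07948.

\bibitem{Davie} A.~M.~Davie. Differential equations driven by rough paths: an approach via discrete approximation. \emph{Appl. Math. Res. Express} (2008).

\bibitem{Douglas} M.~R.~Douglas. Stochastic master fields. \emph{Phys. Lett. B} 344 (1995).

\bibitem{GG} R.~Gopakumar and D.~J.~Gross. Mastering the master field. \emph{Nuclear Phys. B} 451 (1995).

\bibitem{GH} J.~Greensite and M.~B.~Halpern. Quenched master fields. \emph{Nuclear Phys. B} 211 (1983).

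\bibitem{Gub} M.~Gubinelli. Rough solutions for the periodic Korteweg--de Vries equation. \emph{Commun. Pure Appl. Anal.} 11 (2012).

\bibitem{GuHo} M.~Gubinelli and M.~Hofmanov\'a. Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space. \emph{Comm. Math. Phys.} 368 (2019).

\bibitem{GS} A.~Guionnet and D.~Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. \emph{Geom. Funct. Anal.} 18 (2009).

\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162 (2005).

\bibitem{Hairer} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem{tHooft} G.~'t~Hooft. A planar diagram theory for strong interactions. \emph{Nuclear Phys. B} 72 (1974).

\bibitem{Kemp} T.~Kemp. The large-$N$ limits of Brownian motions on $\mathbb{GL}_N$. \emph{Int. Math. Res. Not.} (2016). arXiv:1306.6033.

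\bibitem{Le} K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25 (2020).

\bibitem{Levy} T.~L\'evy. The master field on the plane. \emph{Ast\'erisque} 388 (2017).

\bibitem{Male} C.~Male. The norm of polynomials in large random and deterministic matrices. \emph{Probab. Theory Related Fields} 154 (2012).

\bibitem{MoW} A.~Moinat and H.~Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{MW} J.-C.~Mourrat and H.~Weber. The dynamic $\Phi^4_3$ model comes down from infinity. \emph{Comm. Math. Phys.} 356 (2017).

\bibitem{PW} G.~Parisi and Y.~S.~Wu. Perturbation theory without gauge fixing. \emph{Sci. Sinica} 24 (1981).

\bibitem{Shen} H.~Shen. A stochastic PDE approach to large $N$ problems in quantum field theory: a survey. arXiv:2208.02381.

\bibitem{SSZZ} H.~Shen, S.~Smith, R.~Zhu and X.~Zhu. Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization. \emph{Ann. Probab.} 50 (2022).

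\bibitem{V91} D.~Voiculescu. Limit laws for random matrices and free products. \emph{Invent. Math.} 104 (1991).

\bibitem{V98} D.~Voiculescu. A strengthened asymptotic freeness result for random matrices with applications to free entropy. \emph{Int. Math. Res. Not.} (1998).

\end{thebibliography}

\end{document}
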